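\documentclass[10pt]{amsart}
\title{$\widetilde A_2$ groups over non-Desarguesian planes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 51E24; secondary 20E42, 51E15, 46L80}
\keywords{affine building, triangle presentation, semifield, boundary algebra}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\fk}[1]{{\mathfrak{#1}}}
\DeclareMathOperator{\tr}{tr}
\newcommand{\e}{{\varepsilon}}
\newcommand{\PGL}{{\text{\rm{PGL}}}}
\newcommand{\id}{{\bf 1}}

\begin{document}

\begin{abstract}
An $\widetilde A_2$ group acts freely and transitively on the vertices of a building of type $\widetilde A_2$, so that a single finite projective plane appears at every vertex. The one non-Desarguesian plane known to arise in this way has been the Hughes plane of order $9$, for which N.~Radu found a group by computer. We construct $\widetilde A_2$ groups over infinitely many non-Desarguesian planes. The number of planes of order $q$ which arise is not bounded by any polynomial in $q$, and there are infinitely many torsion free examples whose plane is not self-dual. For these groups the class of the identity in the K-theory of the boundary $C^*$-algebra has the order conjectured by G.~Robertson and T.~Steger.
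\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be a locally finite thick building of type $\widetilde A_2$. Thus $\Delta$ is a simply connected complex of triangles in which the link of each vertex is the incidence graph of a finite projective plane. An \emph{$\widetilde A_2$ group} is a group $\Gamma$ of type rotating automorphisms of $\Delta$ which is free and transitive on the vertices. The same plane then occurs at all vertices, and we call it the \emph{plane of} $\Gamma$. Cartwright, Mantero, Steger and Zappa \cite{cmsz} showed that these groups correspond to combinatorial structures on the plane, called triangle presentations.

Which planes carry a triangle presentation? Every finite Desarguesian plane does \cite{cmsz}, and the plane of a lattice in $\PGL_3$ over a local field is necessarily Desarguesian. The exotic groups of order $3$ in \cite{cmsz} and the infinite exotic families of Lou\'e \cite{lou} also have Desarguesian planes. Buildings with other links can be obtained by free constructions \cite{ron} or from valued ternary rings \cite{vm}, but these methods do not produce lattices. King and Robertson \cite{kr}, in their study of boundary algebras, noted that no $\widetilde A_2$ group with a non-Desarguesian plane was known. Related questions had been asked by Kantor \cite{kan86} and Howie \cite{how}. Radu \cite{rad} answered them by a computer search, which produced a triangle presentation on the Hughes plane of order $9$. To our knowledge that plane has remained the only non-Desarguesian example. We show that it is far from isolated.

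\begin{theorem}\label{main}
\begin{itemize}
\item[(a)] Let $n\ge 3$ and $q=2^{70\cdot 3^{n-1}}$. There are at least $q^{n-2}/\log_2q$ pairwise non-isomorphic non-Desarguesian planes of order $q$, each of which is the plane of an $\widetilde A_2$ group.
\item[(b)] Let $m>1$ be prime to $2\cdot3\cdot5\cdot11\cdot31\cdot41$ and let $q=2^{10m}$. There is a torsion free $\widetilde A_2$ group whose plane has order $q$ and is not self-dual. In particular this plane is not Desarguesian.
\end{itemize}
\end{theorem}

The planes in (a) are coordinatized by Kantor's commutative semifields \cite{kan03}, and those in (b) by Albert's twisted fields \cite{alb61}. No machine computation is used.

Let $\Omega$ be the Furstenberg boundary of $\Delta$ and let $\fk A_\Gamma=C(\Omega)\rtimes\Gamma$. Robertson and Steger \cite{rs} conjectured that $[\id]\in K_0(\fk A_\Gamma)$ has order $(q-1)/(q-1,3)$ for every $\widetilde A_2$ group whose plane has order $q$. Their evidence, and the case proved in \cite{kr}, concern Desarguesian planes. The new groups have $q\equiv1\pmod 3$, and they obey the conjecture.

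\begin{theorem}\label{mainK}
If $\Gamma$ is any of the groups constructed in the proof of Theorem \ref{main}, then $[\id]$ has order $(q-1)/3$ in $K_0(\fk A_\Gamma)$.
\end{theorem}

The construction begins with Hughes's description \cite{hug} of the affine part of a semifield plane by a group and a relative difference set. In our setting the resulting Cayley graph is a union of triangulated tori with $16$ vertices, each of which can be tiled by its ``upward'' or by its ``downward'' triangles. The choice between two such tilings is the device behind the families in \cite[I, Section 5]{cmsz} and \cite{lou}, and Lou\'e also obtains presentations whose link is just the affine part of a Desarguesian plane. The difficulty is to incorporate the points at infinity. We do this by letting each of them, with two exceptions, exchange its line with that of an affine point. The exchange removes three closed geodesics from each torus through the affine point, and what remains is tiled using both orientations. The affine points must be chosen so that no two lie on one torus, and this is done in Section \ref{markings}.

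\section{Background}

\subsection{Triangle presentations}\label{tp}

Let $(P,L)$ be a finite projective plane, with lines regarded as sets of points, and let $\lambda:P\to L$ be a bijection. If $y\in\lambda(x)$, we say that $x\to y$ is an \emph{arrow}; the case $x=y$ is allowed. A \emph{triangle} is a triple $(x,y,z)$, taken up to cyclic permutation, such that $x\to y$, $y\to z$ and $z\to x$ are arrows. These three arrows are distinct unless $x=y=z$. A \emph{triangle presentation} compatible with $\lambda$ is a set $\cl T$ of triangles such that each arrow belongs to exactly one of them. By \cite[I, Theorem 3.4]{cmsz}, which applies to any plane, the group
$$
\Gamma_{\cl T}=\langle P \mid xyz=1 \text{ for } (x,y,z)\in\cl T\rangle
$$
is then an $\widetilde A_2$ group with plane $(P,L)$. Its Cayley graph is the $1$-skeleton of the building.

A nontrivial element of finite order in $\Gamma_{\cl T}$ fixes a point of the building. It fixes no vertex and preserves the directions of edges, so it must rotate a chamber. The three edges of that chamber then have the same label. Hence $\Gamma_{\cl T}$ is torsion free if $\cl T$ contains no triangle $(x,x,x)$.

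We shall use the twisting operation of \cite[II]{cmsz}. If $\phi$ is a collineation which preserves $\cl T$ and satisfies $\phi^3=1$, then
\begin{equation}\label{twist}
\cl T^\phi=\{(x,\phi y,\phi^2z):(x,y,z)\in\cl T\}
\end{equation}
is a triangle presentation on the same plane, compatible with $\phi\circ\lambda$. Here all three cyclic orderings of each triangle of $\cl T$ are used.

\subsection{Semifield planes}

A \emph{presemifield} is a finite abelian group $S\neq0$ with a biadditive product $*$ having no zero divisors. All our presemifields have characteristic $2$. Put $q=|S|$, $E=S\times S$ and $V_a=\{a\}\times S$. The plane $\Pi(S)$ has order $q$ and point set
$$
P=E\sqcup\{\bar a: a\in S\}\sqcup\{\infty\}.
$$
Its lines are the sets
$$
\{(b,a*b+s):b\in S\}\cup\{\bar a\},\qquad V_a\cup\{\infty\},\qquad \ell_\infty=\{\bar a:a\in S\}\cup\{\infty\},
$$
where $a,s\in S$. Presemifields $(S,*)$ and $(S',*')$ are \emph{isotopic} if there are additive bijections $M_1,M_2,N$ with
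\begin{equation}\label{iso}
N(x*y)=M_1x*'M_2y .
\end{equation}
A theorem of Albert \cite{alb60} says that $\Pi(S)\cong\Pi(S')$ if and only if $S$ and $S'$ are isotopic. The dual of $\Pi(S)$ is the plane of the opposite product \cite{knu}.

Make $E$ into a group by the rule
$$
(a,s)(b,s')=(a+b,\ s+s'+a*b),
$$
and write $r_t=(t,0)$. For $x=(a,s)\in E$ we have $xr_t=(a+t,s+a*t)$. Therefore
$$
\ell(x)=\{xr_t:t\in S\}\cup\{\bar a\}
$$
is a line, and $\ell$ is a bijection from $E$ onto the set of lines which miss $\infty$.

\section{The triangle presentation $\cl T$}

Write $\bb F_4=\{0,1,\omega,\omega^2\}$. In this section $S$ is a presemifield which is a vector space over $\bb F_4$ and satisfies the following conditions.
\begin{itemize}
\item[(S1)] $(\omega a)*b=a*(\omega b)$ for all $a,b\in S$.
\item[(S2)] The map $t\mapsto t*t$ is a bijection of $S$.
\end{itemize}
Since $r_t^2=(0,t*t)$, condition (S2) says that if $p\in V_a$ then $t\mapsto pr_t^2$ is a bijection from $S\setminus\{0\}$ onto $V_a\setminus\{p\}$.

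\subsection{Tori}

For $t\ne0$ let
$$
B_t=\{(\delta t,\ t*(\eta t)):\delta,\eta\in\bb F_4\}.
$$

\begin{lemma}\label{B}
The set $B_t$ is a subgroup of $E$, and it is the direct product of the cyclic groups $\langle r_t\rangle$ and $\langle r_{\omega t}\rangle$, each of order $4$. Moreover $r_tr_{\omega t}r_{\omega^2t}=1$.
\end{lemma}

\begin{proof}
By (S1), $(\delta t)*(\delta't)=t*(\delta\delta't)$. Hence $B_t$ is an abelian subgroup, of order $16$. The squares of $r_t$ and $r_{\omega t}$ are the distinct involutions $(0,t*t)$ and $(0,t*(\omega^2t))$, which gives the direct product decomposition. Finally
$$
r_tr_{\omega t}r_{\omega^2t}=\big(0,\ t*(\omega t)+(\omega^2t)*(\omega^2t)\big)=(0,0).\qedhere
$$
\end{proof}

The group $B_t$ depends only on $\bb F_4t$. A \emph{torus} is a coset $xB_t$. A \emph{step} is an ordered pair $(x,xr_t)$ with $t\ne0$. Each step lies in exactly one torus, namely $xB_t$, and each torus contains $48$ steps. By Lemma \ref{B}, the triples
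$$
(x,\ xr_t,\ xr_tr_{\omega t})\qquad\text{and}\qquad (x,\ xr_t,\ xr_tr_{\omega^2t})
$$
are closed paths of three steps. Call them \emph{positive} and \emph{negative} respectively, and identify cyclic permutations. Each step belongs to exactly one positive triple, so the $16$ positive triples of a torus partition its steps.

Given a point $p$ of the torus $pB_t$, the \emph{axial} steps are the twelve pairs
$$
(pr_u^i,\ pr_u^{i+1}),\qquad u\in\{t,\omega t,\omega^2t\},\quad 0\le i\le3 .
$$

\begin{lemma}\label{tile}
The $36$ non-axial steps of $pB_t$ can be partitioned by six positive and six negative triples.
\end{lemma}

\begin{proof}
Denote $pr_t^ir_{\omega t}^j$ by $(i,j)\in\bb Z_4^2$. There are three kinds of step: horizontal steps from $(i,j)$ to $(i+1,j)$, vertical steps from $(i,j)$ to $(i,j+1)$, and diagonal steps from $(i+1,j+1)$ to $(i,j)$. They are axial when $j=0$, $i=0$ and $i=j$ respectively. For $0\le i,j\le3$, take the triples
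\begin{align*}
U(i,j)&=\big((i,j),(i+1,j),(i+1,j+1)\big) &&\text{if } i<j,\\
D(i,j)&=\big((i,j),(i,j+1),(i+1,j+1)\big) &&\text{if } i>j.
\end{align*}
A horizontal step from $(i,j)$ with $j\ge1$ lies in $U(i,j)$ if $i<j$, and in $D(i,j-1)$ otherwise. A vertical step from $(i,j)$ with $i\ge1$ lies in $D(i,j)$ if $i>j$, and in $U(i-1,j)$ otherwise. A diagonal step to $(i,j)$ with $i\ne j$ lies in $U(i,j)$ or $D(i,j)$. So these twelve triples cover all $36$ non-axial steps, and therefore cover nothing else and cover each step once.
\end{proof}

\subsection{The construction}

A \emph{marking} of $S$ is a choice of points $p_a\in V_a$, one for each $a\ne0$, no two of which lie in a common torus. Assume that a marking is given. A torus is \emph{marked} if it contains some $p_a$, and its axial steps are then taken with respect to that point. Define a bijection $\lambda$ from the points to the lines of $\Pi(S)$ by
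\begin{align*}
\lambda(x)&=\ell(x) \quad\text{for unmarked } x\in E, & \lambda(\infty)&=\ell_\infty,\\
\lambda(p_a)&=V_a\cup\{\infty\} \quad (a\ne0), & \lambda(\bar0)&=V_0\cup\{\infty\},\\
\lambda(\bar a)&=\ell(p_a) \quad (a\ne 0).
\end{align*}
Put $P_0=V_0\cup\{\infty\}$, and let $\cl T$ consist of the following triples, in which $a$ and $t$ range over the nonzero elements of $S$.
\begin{itemize}
\item[(T1)] $(\bar a,\ p_ar_t,\ p_ar_t^2)$.
\item[(T2)] $(p_a,\ p_ar_t^2,\ p_ar_t^3)$.
\item[(T3)] $(\infty,\ \bar a,\ p_a)$.
\item[(T4)] $(x,x,\bar0)$, for $x\in P_0$.
\item[(T5)] $(x,x,x)$, for $x\notin P_0\cup\{\bar0\}$.
\item[(T6)] The positive triples of each unmarked torus, and twelve triples as in Lemma \ref{tile} in each marked torus.
\end{itemize}

\begin{proposition}\label{presentation}
The set $\cl T$ is a triangle presentation on $\Pi(S)$, compatible with $\lambda$.
\end{proposition}

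\begin{proof}
We go through all the arrows.

First consider the arrows $x\to xr_t$ with $x\in E$ unmarked and $t\neq0$. These are precisely the steps which do not begin at a marked point. In an unmarked torus each of them occurs once in (T6). In a marked torus $p_aB_t$ the only marked point is $p_a$, so the steps which fail to be arrows are the three axial steps with $i=0$. The axial steps with $i=1$ occur once in (T1), those with $i=2,3$ occur once in (T2), and the non-axial steps occur once in (T6).

The remaining arrows are listed below, together with the triple in which each occurs. Again $a,t\ne0$. The second and third rows use (S2).
$$
\begin{array}{l|l}
\text{arrow} & \text{triple}\\ \hline
\bar a\to p_ar_t & \text{(T1)}\\
x\to\bar a,\quad x\in V_a\setminus\{p_a\} & \text{(T1), with } x=p_ar_t^2\\
p_a\to x,\quad x\in V_a\setminus\{p_a\} & \text{(T2), with } x=p_ar_t^2\\
\infty\to\bar a,\quad \bar a\to p_a,\quad p_a\to\infty & \text{(T3)}\\
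x\to x,\quad x\to\bar0,\quad \bar0\to x,\quad x\in P_0 & \text{(T4)}\\
x\to x,\quad x\notin P_0\cup\{\bar0\} & \text{(T5)}
\end{array}
$$
Every consecutive pair in every triple of $\cl T$ has now appeared exactly once. Thus the triples are triangles, and each arrow belongs to exactly one.
\end{proof}

\subsection{Removing the torsion}

The triangles (T5) give elements of order $3$ in $\Gamma_{\cl T}$. They can be eliminated if $S$ has one more symmetry:
\begin{itemize}
\item[(S3)] $(\omega a)*(\omega b)=\omega^2(a*b)$ for all $a,b\in S$.
\end{itemize}
In this case $\phi(a,s)=(\omega a,\omega^2s)$ is an automorphism of $E$ of order $3$, with $\phi(r_t)=r_{\omega t}$. It extends to a collineation of $\Pi(S)$, with $\phi(\bar a)=\overline{\omega a}$ and $\phi(\infty)=\infty$. The fixed points of this collineation are $(0,0)$, $\bar0$ and $\infty$.

\begin{proposition}\label{torsionfree}
Suppose that {\rm (S3)} holds and that $\phi(p_a)=p_{\omega a}$ for all $a\ne0$. Then $\cl T$ can be chosen to be $\phi$-invariant, and $\Gamma_{\cl T^\phi}$ is torsion free.
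\end{proposition}

\begin{proof}
The families (T1)--(T5) are invariant, and $\phi$ takes positive triples to positive triples. No marked torus is invariant, since it would contain both $p_a$ and $p_{\omega a}$. We may therefore apply Lemma \ref{tile} to one marked torus in each $\phi$-orbit and transport the result by $\phi$. This makes $\cl T$ invariant.

By Section \ref{tp}, it remains to show that $\cl T$ contains no triangle $(x,\phi^{-1}x,\phi^{-2}x)$. The entries of such a triangle form a single $\phi$-orbit. This rules out (T1)--(T3), where exactly one entry has the form $\bar a$ or exactly one is marked. It rules out (T4), since $\bar0$ is fixed, and (T5), since the points there are not fixed. A triangle of this form in (T6) would lie in an invariant torus, which is unmarked, so it would be positive. However $\phi^{-1}x=xr_t$ implies $\phi^{-2}x=xr_tr_{\omega^2t}$, so the triple is negative.
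\end{proof}

\section{Markings}\label{markings}

Fix a field $K$ of order $4^j$, where $j\ge5$. A presemifield $S$ which is a $K$-vector space will be called \emph{$K$-rigid} if it satisfies (S2) and the following two conditions.
\begin{itemize}
\item[(K1)] $(\kappa a)*b=a*(\kappa b)$ for all $a,b\in S$ and $\kappa\in K$.
\item[(K2)] If $a,b\ne0$ and
$$
a*(\alpha a)+a*(\beta b)+b*(\gamma a)+b*(\delta b)=0,
$$
where $\alpha,\beta,\gamma,\delta\in K$ and $\beta\ne\gamma$, then $b\in Ka$.
\end{itemize}
Note that (K1) implies (S1). Let $\tr:K\to\bb F_2$ be the trace.

\begin{lemma}\label{eight}
There exist $\alpha_1,\dots,\alpha_8\in K\setminus\bb F_4$ such that $\tr(\eta\alpha_i)=0$ for all $\eta\in\bb F_4$, and $\tr(\alpha_i\alpha_k)=1$ for $i\ne k$.
\end{lemma}

\begin{proof}
Let $W$ be the orthogonal complement of $\bb F_4$ for the form $\tr(xy)$. It has dimension $2j-2$ over $\bb F_2$. The form is alternating on $W$, because $\tr(x^2)=\tr(x)$. Its radical is $W\cap\bb F_4$, which is zero for odd $j$ and has dimension $2$ for even $j$. So $W$ contains a nondegenerate subspace of dimension $8$. The $8\times8$ matrix over $\bb F_2$ with zeros on the diagonal and ones elsewhere is alternating, and it is its own inverse. It is therefore the Gram matrix of a basis $\alpha_1,\dots,\alpha_8$ of that subspace. No $\alpha_i$ lies in $\bb F_4$, since $\bb F_4$ is orthogonal to $W$.
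\end{proof}

We also need a theorem of Haxell \cite{hax}: if the vertices of a finite graph of maximum degree at most $d$ are partitioned into classes of size at least $2d$, then some independent set meets every class.

\begin{proposition}\label{marking}
A $K$-rigid presemifield has a marking of the form
$$
p_a=\big(a,\ a*(\alpha(a)a)\big),\qquad\text{where}\quad \alpha(a)\in K,\quad\alpha(\omega a)=\alpha(a).
$$
\end{proposition}

\begin{proof}
For $a\neq0$ write $p(a,i)=(a,a*(\alpha_ia))$. Suppose that $p(a,i)$ and $p(b,k)$ lie in a common torus, where $a\ne b$. We claim that
\begin{equation}\label{clash}
i=k\qquad\text{and}\qquad b=\Big(1+\frac1{\alpha_i+\eta}\Big)a\quad\text{for some }\eta\in\bb F_4 .
\end{equation}
In $E$ we have $(a,s)^{-1}(b,s')=(a+b,\ s+s'+a*(a+b))$, and for our two points this element belongs to $B_{a+b}$. Its second coordinate is thus $(a+b)*(\eta(a+b))$ for some $\eta\in\bb F_4$. On expanding, we obtain
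$$
a*\big((\alpha_i+1+\eta)a\big)+a*\big((1+\eta)b\big)+b*(\eta a)+b*\big((\alpha_k+\eta)b\big)=0 .
$$
By (K2), $b=\kappa a$ with $\kappa\in K\setminus\{0,1\}$. By (K1) and the absence of zero divisors,
\begin{equation}\label{quad}
(\alpha_i+1+\eta)+\kappa+(\alpha_k+\eta)\kappa^2=0 .
\end{equation}
Multiply by $\alpha_k+\eta$ and take traces, using $\tr(x+x^2)=0$. This gives
$$
0=\tr\big((\alpha_i+1+\eta)(\alpha_k+\eta)\big)=\tr(\alpha_i\alpha_k).
$$
Hence $i=k$. The left side of (\ref{quad}) now factors as $(1+\kappa)\big(1+(\alpha_i+\eta)(1+\kappa)\big)$, and (\ref{clash}) follows.

Form a graph whose vertices are the pairs $(O,i)$, where $O$ is an orbit of $\bb F_4^\times$ on $S\setminus\{0\}$ and $1\le i\le8$. Join $(O,i)$ to $(O',k)$ if $O\ne O'$ and some torus contains points $p(a,i)$ and $p(b,k)$ with $a\in O$, $b\in O'$. By (\ref{clash}), every vertex has degree at most $4$. Haxell's theorem provides an independent set containing one vertex $(O,i(O))$ for each $O$. Put $\alpha(a)=\alpha_{i(O)}$ for $a\in O$. Points $p_a,p_b$ with $a,b$ in different orbits do not share a torus, by independence. Neither do those with $a\neq b$ in the same orbit, because the ratios in (\ref{clash}) lie outside $\bb F_4$.
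\end{proof}

We now give two families of $K$-rigid presemifields.

\subsection{Kantor's commutative presemifields \cite{kan03}}\label{kantor}

Let
$$
F=F_0\supsetneq F_1\supsetneq\dots\supsetneq F_n=K
$$
be finite fields, with $n\ge1$ and $[F:K]$ odd, and let $T_i:F\to F_i$ be the trace maps. For $\zeta=(\zeta_1,\dots,\zeta_n)\in F^n$ define a $K$-linear map $L=L_\zeta:F\to F_1$ and a commutative product on $F$ by
$$
Lx=\sum_{i=1}^nT_i(\zeta_ix),\qquad x*y=xy+(x\,Ly+y\,Lx)^2 .
$$
Denote the resulting algebra by $S_\zeta$. The descent through the fields $F_i$ in the next proof is the usual argument that $S_\zeta$ has no zero divisors.

\begin{lemma}\label{kantorrigid}
The algebra $S_\zeta$ is a $K$-rigid presemifield.
\end{lemma}

\begin{proof}
For $\kappa\in K$ we have
$$
(\kappa x)*y=\kappa xy+\kappa^2(x\,Ly+y\,Lx)^2=x*(\kappa y),\qquad x*(\kappa x)=\kappa x^2 .
$$
This proves (K1) and (S2). Suppose that the equation in (K2) holds with $b\ne0$, allowing $a=0$. Put $z=a/b$ and $\theta=\beta+\gamma\ne0$. Division by $b^2$ gives
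\begin{equation}\label{descent}
\alpha z^2+\theta z+\delta+\theta^2\big(z\,Lb+L(zb)\big)^2=0 .
\end{equation}
Assume that $z\in F_{i-1}$, where $1\le i\le n$. The traces $T_k$ with $k<i$ contribute nothing to $z\,Lb+L(zb)$, so this element has the form $uz+v$ with $u,v\in F_i$. Then (\ref{descent}) is an equation for $z$ over $F_i$, of degree at most $2$, with nonzero linear coefficient. As $[F:F_i]$ is odd, $z\in F_i$. By induction $z\in K$, which proves (K2). In particular, if $a*b=0$ and $b\ne0$, then $z\in K$ and $0=a*b=zb^2$. So there are no zero divisors.
\end{proof}

The isomorphisms between these planes are studied in \cite{kan03,kw}. The following weak bound is enough for our purposes and has a short proof.

\begin{lemma}\label{count}
Suppose that $[F:F_1]\ge7$, and let $q=|F|=2^d$. For each $\zeta$, there are at most $d(q-1)^2$ values of $\zeta'$ such that $S_{\zeta'}$ is isotopic to $S_\zeta$. If $\zeta\ne0$ then $\Pi(S_\zeta)$ is not Desarguesian.
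\end{lemma}

\begin{proof}
Write $L=L_\zeta$, $L'=L_{\zeta'}$, and suppose that (\ref{iso}) holds. For $k=1,2$, the subspace $W_k=\ker L\cap\ker L'M_k$ has codimension at most $2d/7$ over $\bb F_2$, and
$$
N(xy)=M_1x\cdot M_2y,\qquad x\in W_1,\ y\in W_2 .
$$
Observe that any three multiples of $W_k$ by elements of $F^\times$ have a nonzero intersection. Given $u\in F$, choose nonzero $x,y$ with $x,ux\in W_1$ and $y,uy\in W_2$. Computing $N(uxy)$ in two ways gives
$$
\frac{M_1(ux)}{M_1x}=\frac{M_2(uy)}{M_2y}.
$$
The common value $g(u)$ is therefore independent of $x$ and $y$. Choosing $x\ne0$ with $x,ux,vx\in W_1$ shows that $g$ is additive. Choosing $x\ne0$ with $x,vx,uvx\in W_1$ shows that it is multiplicative. So $g$ is an automorphism of $F$, and $M_k=\mu_kg$ on $W_k$ for some $\mu_k\in F^\times$. Since $\dim W_1+\dim W_2>d$, no nonzero element of $F$ is orthogonal under the trace form to all products $xy$ with $x\in W_1$, $y\in W_2$. These products thus span $F$, and $N=\mu_1\mu_2g$ everywhere.

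Now take any $x\in F$ and any $y\in W_2$, and put $w=g(y)$. Equation (\ref{iso}) becomes
$$
\mu_1\mu_2\big(g(x)w+g(Lx)^2w^2\big)=\mu_2(M_1x)\,w+\mu_2^2(L'M_1x)^2w^2 .
$$
This holds for more than two values of $w$, so we may compare coefficients. The result is
$$
M_1=\mu_1g,\qquad \big(L'(\mu_1g(x))\big)^2=\mu_1\mu_2^{-1}g(Lx)^2 .
$$
Hence $L'$ is determined by $L$ and $(g,\mu_1,\mu_2)$, and $L'=0$ only if $L=0$.

Finally, the additive map $\zeta\mapsto L_\zeta$ is injective. Indeed, if $i$ is the largest index with $\zeta_i\ne0$, then the polynomial $L_\zeta(x)$ has degree less than $q$ and contains the monomial $x^{|F_i|}$. Both assertions follow, since $S_0$ is the field $F$.
\end{proof}

\subsection{Albert's twisted fields \cite{alb61}}\label{albert}

Let $F$ be an extension of $K$ whose degree $m>1$ is prime to $|\PGL_2(K)|$. Then $m$ is odd and $m\ge5$. Write $x^\sigma=x^{|K|}$. For $c\in K\setminus\{0,1\}$, let $S^c$ be $F$ with the product
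$$
x*y=xy^\sigma+cx^\sigma y .
$$

\begin{lemma}\label{albertrigid}
The algebra $S^c$ is a $K$-rigid presemifield which satisfies {\rm (S3)}.
\end{lemma}

\begin{proof}
The product is $K$-bilinear, which gives (K1) and (S3). If $x*y=0$ with $x,y\ne0$, then $c=(y/x)^{\sigma-1}$ has norm $1$ in $K$. That is, $c^m=1$, which is impossible because $m$ is prime to $|K|-1$. Next, $t*t=(1+c)t^{1+|K|}$, and $|K|+1$ is prime to $|K|^m-1$ because $m$ is odd. This proves (S2).

With $z=a/b$, the equation in (K2) reads
$$
(Az+C)z^\sigma=Bz+D,
$$
where $A=(1+c)\alpha$, $B=\beta+c\gamma$, $C=c\beta+\gamma$ and $D=(1+c)\delta$. These coefficients lie in $K$, and $B\ne C$. Suppose that $z\notin K$. If $A=C=0$ then $Bz+D=0$ with $B\neq0$, a contradiction. Otherwise $Az+C\ne0$, and $z^\sigma=(Bz+D)/(Az+C)$. This fraction is not a constant in $K$, so $z^\sigma=h(z)$ for some $h\in\PGL_2(K)$. Then $z^{\sigma^i}=h^i(z)$ for all $i$. Thus the length of the $\sigma$-orbit of $z$ divides both $|\PGL_2(K)|$ and $m$. This forces $z\in K$, which is again a contradiction.
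\end{proof}

The next statement is a special case of the classification in \cite{bjj}. We include a direct proof.

\begin{lemma}\label{dual}
If $c$ generates $K^\times$, then $\Pi(S^c)$ is not self-dual.
\end{lemma}

\begin{proof}
The opposite of $S^c$ is isotopic to $S^{1/c}$, and $1/c$ is not of the form $c^{2^i}$. So it is enough to show that an isotopy (\ref{iso}) from $S^c$ to $S^{c'}$ forces $c'=c^{2^i}$ for some $i$.

Let $|F|=2^d$ and $|K|=2^k$, and take indices modulo $d$. Write $N$, $M_1$, $M_2$ as polynomials $\sum n_ix^{2^i}$, $\sum u_ix^{2^i}$, $\sum v_ix^{2^i}$. Let $Z_{il}$ be the coefficient of $x^{2^i}y^{2^l}$ in (\ref{iso}). From the left side,
$$
Z_{i,i+k}=n_i,\qquad Z_{i+k,i}=n_ic^{2^i},
$$
and all other entries vanish. From the right side, $Z=u\,\tilde v^{T}+c'\,\tilde u\,v^{T}$, where $\tilde u_i=u_{i-k}^\sigma$ and $\tilde v_i=v_{i-k}^\sigma$. It follows that $Z$ has rank exactly $2$, and that its column space is spanned by $u$ and $\tilde u$.

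Call $\{i,i+k\}$ an edge if $n_i\ne0$. The edges form a subgraph of a disjoint union of $m$-cycles, with $m\ge5$. Two disjoint edges would give a nonsingular $4\times4$ principal submatrix of $Z$. So there is one edge, or there are two adjacent edges $\{i,i+k\}$ and $\{i+k,i+2k\}$. In the second case the column space is spanned by the standard basis vector $e_{i+k}$ and a vector with support $\{i,i+2k\}$. As $\tilde u_{i+3k}=0$, we get $u_{i+2k}=0$, so $u$ is a multiple of $e_{i+k}$. But then $\tilde u$ is not in the column space.

There is thus a single edge $\{i,i+k\}$. The supports of $u$ and $\tilde u$ lie in this edge, so $u$ is supported at $i$. The same holds for $v$, by considering rows. Now $n_i=u_iv_i^\sigma$ and $n_ic^{2^i}=c'u_i^\sigma v_i$. Hence the element $c^{2^i}/c'=(u_i/v_i)^{\sigma-1}$ of $K$ has norm $1$, and so it equals $1$.
\end{proof}

\section{The main results}

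Propositions \ref{presentation}, \ref{torsionfree} and \ref{marking} combine as follows.

\begin{corollary}\label{rigid}
Let $K$ be a field of order $4^j$, with $j\ge5$, and let $S$ be a $K$-rigid presemifield. Then $\Pi(S)$ is the plane of an $\widetilde A_2$ group $\Gamma_{\cl T}$. If $S$ also satisfies {\rm (S3)}, then $\Pi(S)$ is the plane of a torsion free $\widetilde A_2$ group $\Gamma_{\cl T^\phi}$.
\end{corollary}

\begin{proof}
The first statement is immediate. For the second, (S3) and the equality $\alpha(\omega a)=\alpha(a)$ show that the marking of Proposition \ref{marking} satisfies $\phi(p_a)=p_{\omega a}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $|K|=2^{10}$. For (a), choose the fields of Section \ref{kantor} with $[F:F_1]=7$ and $[F_{i-1}:F_i]=3$ for $2\le i\le n$, so that $|F|=q$. Corollary \ref{rigid} applies to every $S_\zeta$, by Lemma \ref{kantorrigid}. By Lemma \ref{count} and Albert's theorem, the nonzero values of $\zeta$ give at least
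$$
\frac{q^n-1}{(q-1)^2\log_2q}\ \ge\ \frac{q^{n-2}}{\log_2q}
$$
non-isomorphic planes, none of them Desarguesian.

For (b), note that $|\PGL_2(K)|=2^{10}\cdot3\cdot5^2\cdot11\cdot31\cdot41$. Apply Corollary \ref{rigid} to $S^c$, where $c$ generates $K^\times$, and use Lemmas \ref{albertrigid} and \ref{dual}.
\end{proof}

\begin{remark}
The buildings in Theorem \ref{main} are not Bruhat--Tits, since their links are not Desarguesian. By \cite[Theorem 1.1]{bcl}, every finite dimensional linear representation of the groups therefore has finite image. The planes in (a) are self-dual, so the non-isomorphic ones have non-isomorphic incidence graphs. Quasi-isometric thick $\widetilde A_2$ buildings are isomorphic \cite{krw}. The corresponding groups thus lie in distinct quasi-isometry classes.
\end{remark}

\subsection{K-theory}

Let $\cl S$ be a triangle presentation compatible with a bijection $\lambda$, on a plane of order $q$, and let $\Gamma=\Gamma_{\cl S}$. King and Robertson \cite{kr} define an abelian group $A_{\cl S}$, with generators $P\cup\{\e\}$ and relations
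\begin{equation}\label{AT}
x+y+z=\e\quad\big((x,y,z)\in\cl S\big),\qquad x+\sum_{y\in\lambda(x)}y=\e\quad(x\in P),\qquad \sum_{x\in P}x=\e .
\end{equation}
They show that there is a homomorphism $A_{\cl S}\to K_0(\fk A_\Gamma)$ which sends $\e$ to $[\id]$. On the other hand, the order of $[\id]$ is at least $(q-1)/(q-1,3)$, by \cite{rs}.

\begin{proposition}\label{eps}
Let $\cl S$ be the presentation $\cl T$ of Proposition \ref{presentation}, or the presentation $\cl T^\phi$ of Proposition \ref{torsionfree}. Then $\frac{q-1}3\,\e=0$ in $A_{\cl S}$.
\end{proposition}

\begin{proof}
Treat both cases at once by taking $\phi=1$ in the first. For $z\in P$, let $z^\natural$ be the element $z+\phi z+\phi^2z$ of $A_{\cl S}$. By (T5) and (\ref{twist}), $z^\natural=\e$ if $z\notin P_0\cup\{\bar0\}$.

Let $x\in P_0$. By (T4),
$$
x+\phi x+\bar0=\e=\phi x+\phi^2x+\bar0 .
$$
So $x=\phi^2x$ in $A_{\cl S}$, and applying this to $\phi^2x$ gives $\phi^2x=\phi x$. Hence $x^\natural=3x$ and $2x+\bar0=\e$.

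The line $\lambda(x)$ contains a point $z$ outside $P_0\cup\{\bar0\}$. Let $(x,z,z')$ be the triangle of $\cl T$ containing the arrow $x\to z$. All arrows between points of $P_0\cup\{\bar0\}$ belong to (T4), so $z'\notin P_0\cup\{\bar0\}$ as well. Add the relations coming from the triangles $(\phi^ix,\phi^iz,\phi^iz')$, for $i=0,1,2$. This gives $x^\natural+z^\natural+z'^{\,\natural}=3\e$. Therefore $3x=\e$, and so $x=\bar0$ in $A_{\cl S}$.

In both presentations the line assigned to $\bar0$ is $P_0$, which has $q+1$ points. The second relation in (\ref{AT}) now reads $(q+2)\cdot\bar0=\e=3\cdot\bar0$. It follows that $\frac{q-1}3\,\e=(q-1)\cdot\bar0=0$.
\end{proof}

Theorem \ref{mainK} follows from this Proposition and the two results quoted before it.

\begin{remark}
We do not settle the Robertson--Steger conjecture for arbitrary $\widetilde A_2$ groups. The construction is also confined to even order, since (S2) fails in odd characteristic, where $t*t=(-t)*(-t)$. We do not know whether infinitely many non-Desarguesian planes of odd order carry triangle presentations.
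\end{remark}

\end{document}
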